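\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}

\theoremstyle{definition}
\newtheorem{dfn}[prop]{Definition}
\newtheorem{lab}[prop]{}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\m}{{\mathfrak{m}}}
\newcommand{\calA}{{\mathcal{A}}}
\newcommand{\calC}{{\mathcal{C}}}
\newcommand{\calD}{{\mathcal{D}}}
\newcommand{\calN}{{\mathcal{N}}}
\newcommand{\calO}{{\mathcal{O}}}
\newcommand{\calU}{{\mathcal{U}}}
\DeclareMathOperator{\sxdeg}{sxdeg}
\DeclareMathOperator{\epi}{epi}
\DeclareMathOperator{\conv}{conv}
\newcommand{\bil}[2]{\langle #1,\,#2\rangle}
\renewcommand{\setminus}{\smallsetminus}
\renewcommand{\subset}{\subseteq}
\renewcommand{\supset}{\supseteq}
\newcommand{\sa}{semialgebraic}

\begin{document}

\title[The Helton--Nie conjecture outside codimension three]
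{The Helton--Nie conjecture holds\\outside codimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Convex \sa\ sets need not have semidefinite representations. We show
that the failure is always confined to a small part of the boundary.
For every closed convex \sa\ set $K\subset\R^n$ there is a closed \sa\
set $Z$ with $\dim(Z)\le n-3$ such that $K\cap P$ is second-order cone
representable for every polytope $P$ disjoint from $Z$. No smoothness
or curvature is assumed. The bound $n-3$ is optimal for every $n\ge4$.
If linear matrix inequalities of arbitrary size are admitted, it cannot
be lowered beyond $n-4$ for any $n\ge5$.
\end{abstract}

\maketitle


\section*{Introduction}

A convex set $K\subset\R^n$ can serve as the feasible set of a
semidefinite program if it is a \emph{spectrahedral shadow}, that is, if
$$K\>=\>\Bigl\{x\in\R^n\colon\exists\,y\in\R^k\ \
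A_0+\sum_ix_iA_i+\sum_jy_jB_j\succeq0\Bigr\}$$
for suitable real symmetric matrices $A_i,\,B_j$. Averkov \cite{av}
writes $\sxdeg(K)\le d$ if these matrices can be chosen block-diagonal
with common blocks of size at most $d$. The sets with $\sxdeg(K)\le2$
are those accessible to second-order cone programming. We call them
\emph{socr} (second-order cone representable).

Nemirovski \cite{nem} asked whether all convex \sa\ sets are
spectrahedral shadows, and Helton and Nie \cite{hn09} conjectured that
they are. Scheiderer disproved the conjecture \cite{sch:hn}. The known
counterexamples now include cones of non-negative forms, copositive
cones \cite{bkt} and, according to a recent preprint \cite{oai}, some
hyperbolicity cones. General positive results are of two kinds. The
first kind assumes low dimension. Closed convex \sa\ sets in the plane
are socr \cite{sch:sxdeg}, and closed convex hulls of \sa\ curves in
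$\R^n$ satisfy $\sxdeg\le1+\lfloor\frac n2\rfloor$
\cite{sch:curv,sch:nspace}. The second kind assumes regularity. A
compact convex \sa\ set with smooth boundary of strictly positive
curvature is a spectrahedral shadow \cite{hn09,hn10}, and is even socr
\cite{sch:smooth}.

For compact sets, representability is a local property of the boundary
\cite{hn09}. So one may ask where the conjecture fails, and how large
this locus can be. By the results just quoted, it consists of points at
which the boundary is singular or has a vanishing principal curvature.
Such points may well fill the entire boundary, as they do for a cone.

Our main result (Theorem \ref{mainthm}) applies to every closed convex
\sa\ set $K\subset\R^n$. It says that $K$ is locally socr outside a
\sa\ set of dimension at most $n-3$. Thus no obstruction occurs at a
general point of a stratum of codimension one or two, whatever the
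singularity along the stratum may be, and however many principal
curvatures vanish there. For $n=2$ the exceptional set is empty, and we
recover the theorem of \cite{sch:sxdeg} for compact sets.

The bound $n-3$ is attained for every $n\ge4$. Allowing blocks of
arbitrary size can improve it by at most one: for $n\ge5$ there are sets
that fail to be local spectrahedral shadows along a set of dimension
$n-4$ (Theorem \ref{sharp}). We do not decide whether $n-3$ or $n-4$ is
the correct bound for spectrahedral shadows. Nor do we settle the
conjecture in $\R^3$ or $\R^4$, where our theorem confines a possible
failure to finitely many points or to a curve, respectively.

The proof writes the Bregman divergence of a convex \sa\ function as a
sum of squares of kernels of rank two. That such an identity gives a
representation is the factorization principle of Gouveia, Parrilo and
Thomas \cite{gpt}, in the form developed in \cite{sch:sxdeg}. From
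\cite{sch:sxdeg,sch:smooth} we also take the method of absorbing small
errors in a tensor product of local rings, which suffices at points of
positive curvature. The new ingredient is a normal form for the tangent
hyperplanes near a general point of a hypersurface (Proposition
\ref{normalform}). The curvature may degenerate there at many different
rates, and the normal form extracts a positive definite quadratic form
for each rate.

Section \ref{results} states the results, and Section \ref{reducts}
reduces them to a local assertion about kernels. Section \ref{kernels}
provides the rules for absorbing errors. After an outline in Section
\ref{outline}, the normal form is constructed in Section \ref{nf}, and
the main theorem is proved in Section \ref{proof}. Section
\ref{optimal} contains the examples.


\section{Main result}\label{results}

\begin{lab}\label{basics}
Affine images, affine preimages and finite intersections of socr sets
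are socr. So are the conic hull of an socr set, the convex hull of a
finite union of socr sets, and the dual of an socr cone. See
\cite[Lemma 1.4, Props.\ 1.6 and 1.7]{sch:sxdeg}. For \sa\ sets and Nash
functions we refer to \cite{bcr}. A set of negative dimension is
understood to be empty.
\end{lab}

\begin{dfn}
A convex set $K\subset\R^n$ is \emph{locally socr} at $p\in\R^n$ if
$K\cap P$ is socr for some polytope $P$ that is a neighborhood of $p$.
Being \emph{locally a spectrahedral shadow} at $p$ is defined in the
same way.
\end{dfn}

\begin{thm}\label{mainthm}
Let $K\subset\R^n$ be a closed convex \sa\ set. There is a closed \sa\
set $Z\subset K$ with $\dim(Z)\le\dim(K)-3$ such that $K\cap P$ is socr
for every polytope $P$ disjoint from $Z$.
\end{thm}

\begin{thm}\label{sharp}
{\rm(a)} For every $n\ge4$ there are a compact convex \sa\ set
$K\subset\R^n$ and a \sa\ set $Z\subset K$ of dimension $n-3$ such that
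$K$ is not locally socr at any point of $Z$.

{\rm(b)} For every $n\ge5$ there are a compact convex \sa\ set
$K\subset\R^n$ and a \sa\ set $Z\subset K$ of dimension $n-4$ such that
$K$ is not locally a spectrahedral shadow at any point of $Z$.
\end{thm}

We will prove Theorem \ref{mainthm} in a version for functions. Write
$\epi(f|_P)=\{(x,t)\in P\times\R\colon t\ge f(x)\}$.

\begin{thm}\label{mainthm2}
Let $U\subset\R^m$ be open, convex and \sa, and let $f\colon U\to\R$ be a
convex \sa\ function. There is a \sa\ set $Z$, closed in $U$ and with
$\dim(Z)\le m-2$, such that $\epi(f|_P)$ is socr for every polytope
$P\subset U\setminus Z$.
\end{thm}

\begin{proof}[Proof of \ref{mainthm2} $\Rightarrow$ \ref{mainthm}]
Passing to the affine hull, we may assume that $0$ is an interior point
of $K$. The gauge $f(x)=\inf\{t>0\colon x\in tK\}$ is a convex \sa\
function on $\R^n$, and $cK=\{f\le c\}$ for $c>0$. Let $Z_1$ be the set
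given by Theorem \ref{mainthm2}. For all but finitely many $c>0$ the set
$Z_2=Z_1\cap\{f=c\}$ has dimension at most $n-3$. Fix such $c$. Then
$cK$ is locally socr at every point outside $Z_1$, and trivially at
every point where $f\ne c$. So $K$ is locally socr outside
$Z=c^{-1}Z_2$. A polytope $P$ disjoint from $Z$ is covered by finitely
many polytopes $P_i$ with $K\cap P_i$ socr, and
$K\cap P=\conv\bigcup_i(K\cap P_i\cap P)$ is socr.
\end{proof}

Dually, linear optimization over an arbitrary compact \sa\ set has exact
second-order cone relaxations, once a set of objectives of codimension
two is avoided:

\begin{cor}
Let $S\subset\R^n$ be a non-empty compact \sa\ set. There is a closed
\sa\ set $Z\subset\R^n$ with $\dim(Z)\le n-2$ that has the following
property. For every compact set $T\subset\R^n\setminus Z$ there is an
socr set $K\supset S$ with
$\max_{x\in K}c\cdot x=\max_{x\in S}c\cdot x$ for all $c\in T$.
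\end{cor}

\begin{proof}
Apply Theorem \ref{mainthm2} to $f(c)=\max_{x\in S}c\cdot x$, and cover
$T$ by finitely many polytopes $P_i$ disjoint from $Z$. Let $K$ be the
set of $x$ with $c\cdot x\le t$ for all
$(c,t)\in\bigcup_i\epi(f|_{P_i})$. This set is socr by \ref{basics}, and
it has the required maxima.
\end{proof}


\section{First reduction steps}\label{reducts}

\begin{lab}\label{XY}
Fix $f\colon U\to\R$ as in Theorem \ref{mainthm2}, and recall that $f$ is
locally Lipschitz. Let $V=\R^{m+2}$ and put $X(x)=(1,x,f(x))\in V$. If
$f$ is differentiable at $y$, let $Y(y)\in V^*$ be the linear form with
last coefficient $1$ that defines the tangent hyperplane to the graph at
$y$. So
$$D(x,y)\>:=\>\bil{X(x)}{Y(y)}\>=\>f(x)-f(y)-\nabla f(y)\cdot(x-y)
\>\ge\>0.$$
Let $L\subset V^*$ be the space of forms with last coefficient $0$. It
has dimension $m+1$ and is identified with the space of affine functions
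on $\R^m$. All derivatives of $Y$ lie in $L$. Wherever $f$ is smooth we
have
\begin{equation}\label{contact}
\bil XY\>=\>\bil{\xi X}Y\>=\>\bil X{\xi Y}\>=\>0
\end{equation}
for every vector field $\xi$. The Hessian of $f$ is the positive
semidefinite symmetric form
\begin{equation}\label{hess}
H(\xi,\eta)\>=\>-\bil{\xi X}{\eta Y}\>=\>\bil X{\xi\eta Y}\>=\>
\bil{\xi\eta X}Y.
\end{equation}
\end{lab}

\begin{dfn}
A function on a product of two sets is a \emph{sum of binomial squares}
if it is a finite sum of functions
$\bigl(a_1(x)b_1(y)+a_2(x)b_2(y)\bigr)^2$, with arbitrary real-valued
$a_i,\,b_i$. A point $p\in U$ is \emph{good} if some neighborhood of $p$
has a dense subset $S$ such that $f$ is differentiable at the points of
$S$ and $D$ is a sum of binomial squares on $S\times S$.
\end{dfn}

\begin{lem}\label{goodsocr}
If all points of a polytope $P\subset U$ are good, then $\epi(f|_P)$ is
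socr.
\end{lem}

\begin{proof}
(Compare \cite[Sect.~2]{sch:sxdeg}.) By compactness and \ref{basics} we
may assume that $P$ is a cube, and that $D$ is a sum of binomial squares
on $S\times S$ with $S$ dense in $P$. So there are finitely many spaces
$U_i$ of functions on $S$, of dimension at most two, such that every
$D(\cdot,y)$ with $y\in S$ is a sum of squares of elements of
$\bigcup_iU_i$. Let $C$ be the cone of those $\ell\in V^*$ that have
non-negative last coefficient and for which $\bil X\ell|_S$ is such a
sum of squares. Gram matrices of size two show that $C$ is socr. Hence
so is $E=\{(x,t)\in P\times\R\colon(1,x,t)\in C^*\}$. Continuity of $f$
gives $\epi(f|_P)\subset E$. Conversely $C$ contains $Y(y)$ for all
$y\in S$. As $S$ is dense and $\nabla f$ is bounded on $S$, this gives
$E\subset\epi(f|_P)$.
\end{proof}

\begin{lab}\label{reduct}
Decompose $U$ into finitely many Nash cells, in such a way that on each
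open cell $f$ is Nash and its Hessian has constant rank. Let $\Sigma$ be
a cell of dimension $m-1$. Call an ultrafilter $\calU$ of \sa\ subsets
of $\Sigma$ \emph{generic} if all its members have dimension $m-1$. We
shall prove:
\begin{itemize}
\item[(G1)] Every point of an open cell is good.
\item[(G2)] Every generic ultrafilter on $\Sigma$ has a member that
consists of good points.
\end{itemize}
By (G2), finitely many \sa\ sets of good points cover $\Sigma$ up to a
set of smaller dimension, since otherwise the complements of all such
sets would lie in one generic ultrafilter. So the points that are not
good are contained in a \sa\ set of dimension at most $m-2$. Taking for
$Z$ its closure in $U$, we get Theorem \ref{mainthm2} from Lemma
\ref{goodsocr}.
\end{lab}

\begin{lab}\label{generic}
Fix $\Sigma$ and a generic ultrafilter $\calU$. From now on $W$ denotes
a member of $\calU$ that is open in $\Sigma$. We may replace $W$ by a
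smaller such member finitely many times, and will do so without comment.
In this way any given \sa\ function on $W$ becomes Nash and of constant
sign ($+$, $-$ or $0$), any given Nash map gets constant rank, and any
given Nash immersion becomes injective. In particular we have Nash
coordinates $z=(z_1,\dots,z_{m-1})$ on $W$. Linear algebra with
functions on $W$ is meant over the field of their germs along $\calU$.

Let $e$ be a unit normal field on $W$. Points near $W$ are written
$x=x_0(z)+u\,e(z)$ with $x_0(z)\in W$. The \emph{positive side} is $u>0$.
By the Puiseux theorem with parameters (see \cite{paw}), a locally
bounded \sa\ function on the positive side becomes, after substituting
$u=s^M$ for suitable $M\ge1$, a Nash function of $(z,s)$ on a
neighborhood of $W\times\{0\}$. This applies to $f$ and its partial
derivatives. So $X$ and $Y$ have entries in the ring $\calO$ of germs of
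Nash functions along $W\times\{0\}$, $W\in\calU$. This is a discrete
valuation ring with uniformizer $s$. We write $O(s^r)$ for elements of
$s^r\calO$, and $X_0,\,Y_0$ for the restrictions of $X,\,Y$ to $s=0$.
Since $f$ is locally Lipschitz,
\begin{equation}\label{lip}
X\>=\>X_0+O(s^M)
\end{equation}
in these coordinates. The same remarks apply to the negative side.

More generally, Nash coordinates $(z,s)$ near $W\times\{0\}$ are
\emph{adapted} if $s=0$ describes $W$ and $s>0$ describes the positive
side. In adapted coordinates we write $\partial_i=\partial/\partial z_i$
and expand $Y=\sum_{r\ge0}s^rY_r(z)$. Note that $Y_r\in L$ for $r>0$,
and that the $m$ vectors $X_0,\,\partial_iX_0$ are linearly independent
as linear forms on $L$.
\end{lab}


\section{Complements on sums of binomial squares}\label{kernels}

\begin{lab}
Let $\calN$ be the ring of Nash germs at the origin in variables
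$z_1,\dots,z_d,s$, and let $\calA=\calN\otimes_\R\calN$. For $g\in\calN$
we write $g$ for $g\otimes1$ and $g'$ for $1\otimes g$. Put
$$\Delta g=g'-g,\qquad
dg=\sum_i\partial_ig\cdot\Delta z_i+\partial_sg\cdot\Delta s,\qquad
Tg=\Delta g-dg.$$
Thus $Tg$ is the first order Taylor remainder of $g$. Expanding
$s'^{\,r}g'=s'^{\,r}(g+dg+Tg)$ gives
\begin{equation}\label{product}
T(s^rg)\>=\>g\,T(s^r)+\Delta(s^r)\,dg+s'^{\,r}\,Tg.
\end{equation}
We regard elements of $\calA$ as germs of functions of two points. Let
$\beta(0)$ be the value of $\beta\in\calA$ when both points are the
origin, and let $\m=\{\beta\colon\beta(0)=0\}$. Let $\calC\subset\calA$
be the convex cone of elements that are sums of binomial squares on the
part $s,\,s'>0$ of some neighborhood of the origin. It contains
$(\Delta g)^2$ for $g\in\calN$, hence every positive semidefinite real
quadratic form in elements $\Delta g_1,\dots,\Delta g_k$. It is stable
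under multiplication by $s$ and by $s'$. Moreover
\begin{equation}\label{unit}
\beta\,\calC\subset\calC\quad\text{whenever }\beta(0)>0.
\end{equation}
Indeed, such $\beta$ is a sum of products $gh'$ with $g(0),\,h(0)>0$.
This observation is from \cite[Prop.~3.5]{sch:sxdeg}, and it follows
from the identity
$2(\varepsilon^2+gh')=(\varepsilon+g)(\varepsilon+h')+
(\varepsilon-g)(\varepsilon-h')$.
\end{lab}

\begin{dfn}
Fix $\theta\in\calC$. An element $E\in\calA$ is \emph{dominated} (by
$\theta$) if $c\theta\pm E\in\calC$ for some real $c>0$, and
\emph{negligible} if this holds for all real $c>0$. The sets of these
elements are denoted $\calD$ and $\calD_0$. We write $\equiv$ for
congruence modulo $\calD_0$.
\end{dfn}

Note that an element congruent to $\varepsilon\theta+q$, with
$\varepsilon>0$ and $q\in\calC$, lies in $\calC$.

\begin{lem}\label{rules}
{\rm(a)} $\calD$ and $\calD_0$ are ideals of $\calA$, and
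$\m\calD\subset\calD_0$.

{\rm(b)} If $q\in\calC$, $\beta(0)>0$ and $\beta q\in\calD$, then
$q\in\calD$.

{\rm(c)} Let $A,\,B\in\calD$ and $E\in\calA$ satisfy
$A+tE+t^2B\in\calC$ for all $t\in\R$. Then $E\in\calD$. If $A$ or $B$ is
negligible, so is $E$.
\end{lem}

\begin{proof}
(a) Every element of $\calA$ is a difference of two elements $\beta$
with $\beta(0)>0$, and $(c-\beta)\theta\in\calC$ for $c>\beta(0)$. So
both sets are ideals by \eqref{unit}. If $c\theta\pm E\in\calC$ and
$\beta\in\m$, then for every $\varepsilon>0$
$$2(\varepsilon c\theta\pm\beta E)\>=\>
(\varepsilon\pm\beta)(c\theta+E)+(\varepsilon\mp\beta)(c\theta-E)
\>\in\>\calC.$$
(b) Use $c\theta-\varepsilon q=(c\theta-\beta q)+(\beta-\varepsilon)q$
with $0<\varepsilon<\beta(0)$.
(c) For $t>0$ we have $t^{-1}A+tB\pm E\in\calC$. Choose $t$ large if $A$
is negligible, and small if $B$ is.
\end{proof}

The next lemma is a weighted form of an argument in
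\cite[Sect.~3]{sch:smooth}.

\begin{lem}\label{taylor}
Let $t=(t_1,\dots,t_k)$ be some of the variables $z_1,\dots,z_d,s$, let
$r\ge0$, and assume $s'^{\,r}(\Delta t_i)^2\in\calD$ for all $i$. Then
every Nash germ $g(t)$ satisfies $s'^{\,r}Tg\in\calD$ and
$$s'^{\,r}\,Tg\>\equiv\>\frac{s'^{\,r}}2\sum_{i,j}
\frac{\partial^2g}{\partial t_i\partial t_j}(0)\,\Delta t_i\,\Delta t_j.$$
\end{lem}

\begin{proof}
Let $J\subset\m$ be the ideal generated by the $\Delta h$, for all Nash
germs $h(t)$. By the Artin--Mazur description \cite[Ch.~8]{bcr}, such a
germ is a component of a tuple $y(t)$ of Nash germs that solves a square
polynomial system $F(t,y(t))=0$ whose Jacobian matrix $F_y$ is
invertible at $t=0$. Subtracting the two copies of this system gives
$M_1\Delta y+M_2\Delta t=0$, with matrices $M_1,\,M_2$ over $\calA$ and
with $\beta=\det(M_1)$ satisfying $\beta(0)\ne0$. So $\beta\,\Delta h$
lies in the ideal generated by the $\Delta t_i$. By \ref{rules}(c) all
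$s'^{\,r}\Delta t_i\Delta t_j$ are dominated. Hence
$s'^{\,r}(\Delta h)^2\in\calD$ by \ref{rules}(b), and polarization gives
$s'^{\,r}J^2\subset\calD$.

Taylor's formula for polynomials shows that the entries of
$F_y\Delta y+F_t\Delta t$ lie in $J^2$. Since $F_y$ is invertible over
$\calN$, this means $Th\in J^2$. In particular, $\Delta h$ is a real
linear combination of the $\Delta t_i$ modulo $\m J$. Therefore
$Tg\in J^2$ is a real quadratic form in the $\Delta t_i$ modulo
$\m J^2$. Elements of $\m J^2$ vanish to third order at the origin, so
this form is the one stated. Finally $s'^{\,r}\m J^2\subset\calD_0$.
\end{proof}

\begin{lem}\label{cross}
Let $I$ be the ideal generated by $s$ and $s'$. Let $r\ge2$, and assume
$I^{r-2}(\Delta s)^2\subset\calD$. If $s'^{\,r}(\Delta z_i)^2$ is
dominated, or negligible, then the same holds for all elements of
$I^{r-1}\Delta s\,\Delta z_i$.
\end{lem}

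\begin{proof}
Modulo $I^{r-2}(\Delta s)^2\Delta z_i\subset\calD_0$, the ideal in
question is generated by $E=s'^{\,r-1}\Delta s\,\Delta z_i$. Put
$A=s'^{\,r-2}(\Delta s)^2$ and $B=s'^{\,r}(\Delta z_i)^2$. For $t\in\R$
the germ $h=1+tz_i$ is a unit, and
$\Delta(sh)=h\,\Delta s+ts'\Delta z_i$. So
$$hA+2tE+h^{-1}t^2B\>=\>h^{-1}s'^{\,r-2}\bigl(\Delta(sh)\bigr)^2
\>\in\>\calC.$$
Adding $(2-h)A+(2-h^{-1})t^2B\in\calC$ we get $A+tE+t^2B\in\calC$. Now
apply \ref{rules}(c).
\end{proof}


\section{Outline of the proof}\label{outline}

By \eqref{contact}, the kernel $D=\bil X{Y'}$ equals $\bil X{TY}$. We
want to expand $Y=\sum_rs^rY_r$ and apply \eqref{product} term by term.
For this to be useful, the coordinates have to be chosen so that no
cancellation hides the true size of $D$. We assign to each $z_i$ a
weight $c_i$, the first exponent $r$ for which $Y_r$ depends on $z_i$.
In suitable coordinates, the variables of weight $c$ contribute
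$s'^{\,c}$ times a positive definite form in their differences. This
comes from a dimension count, and it is here that $\Sigma$ has to be a
hypersurface. The variable $s$ contributes a trinomial in $s$ and $s'$,
determined by the first two positive exponents $b<a$ that occur in $Y$.

All other terms are negligible, except possibly the products of
$\Delta(s^b)$ with differences of variables of weight zero. We show
that either these products can be made negligible by the choice of
coordinates, or else they fit into a larger positive definite form.
Pairs of points on opposite sides of $\Sigma$ need a separate and
shorter computation.


\section{A normal form for the tangent hyperplanes}\label{nf}

We keep the conventions of \ref{generic} and work on the positive side.
For $\ell\in L$ let $\ell(e)$ denote the derivative of the affine
function $\ell$ in the direction $e$.

\begin{prop}\label{normalform}
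There are adapted coordinates and weights
$c_1,\dots,c_{m-1}\in\{0,1,2,\dots,\infty\}$ with the following
properties.
\begin{itemize}
\item[(N1)]
$\partial_iY_r=0$ for $r<c_i$, and $\bil{X_0}{\partial_iY_r}=0$ for
$r=c_i$.
\item[(N2)]
For every finite $c$, the matrix
$H_c=\bigl(\bil{X_0}{\partial_i\partial_jY_c}\bigr)_{c_i=c_j=c}$ is
positive definite.
\end{itemize}
Moreover, either $Y=Y_0$, or there are integers $0<b<a$ with
$$Y\>=\>Y_0+s^bY_b+s^aY_a+O(s^{a+1})$$
such that the following hold, where $\kappa=\bil{X_0}{Y_a}$ and
$g=\bigl(\bil{X_0}{\partial_iY_b}\bigr)_{c_i=0}$.
\begin{itemize}
\item[(N3)]
$\kappa>0$ and $\bil X{Y_b}=-\frac ab\kappa s^{a-b}+O(s^{a-b+1})$. If
$c_i=b$ then $\bil X{\partial_iY_b}=O(s^{a-b})$.
\item[(N4)]
One of the following is true:
{\rm(i)} $\bil X{\partial_iY_b}=O(s^{a-b})$ also for $c_i=0$;
{\rm(ii)} $a<2b$;
{\rm(iii)} $a=2b$, and
$G=\bigl(\begin{smallmatrix}H_0&g\\g^t&2\kappa\end{smallmatrix}\bigr)$
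is positive definite.
\item[(N5)]
The affine function $\nu=Y_b-\sum_{c_i=0}(H_0^{-1}g)_i\,\partial_iY_0$
vanishes on the tangent hyperplane of $W$, and $\nu(e)<0$.
\end{itemize}
\end{prop}

The proof takes up this section. By the constant rank theorem we can
choose $z$ on $W$ so that $Y_0$ depends only on the variables
$z^0=(z_i)_{i\in I_0}$, and the $\partial_iY_0$ ($i\in I_0$) are
linearly independent. These variables get weight $0$.

\begin{lem}\label{levelzero}
$H_0$ is positive definite.
\end{lem}

\begin{proof}
We use the coordinates $x=x_0(z)+ue(z)$, $u=s^M$. At $s=0$ the form $H$
is positive semidefinite on the span of all $\partial_i$. If $H_0$ were
singular, there would be a field
$\xi=\sum_{i\in I_0}\xi_i(z)\partial_i\ne0$ in the kernel of this form.
Then $\ell=\xi Y_0$ is a nonzero element of $L$ that annihilates $X_0$
and all $\partial_iX_0$. Hence $\ell(e)\ne0$, and $Y_0,\,\ell$ span the
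annihilator of these $m$ vectors in $V^*$.

We have $\bil{\xi^2X_0}{Y_0}=0$. Along an integral curve $z(t)$ of $\xi$,
the non-negative function $\bil{X_0(z(t))}{Y_0(z(0))}$ thus vanishes at
$t=0$ together with its first two derivatives. So its third derivative
vanishes too, which means $\bil{\xi^3X_0}{Y_0}=0$. Applying $\xi$ to
$\bil{\xi^2X_0}{Y_0}=0$ we get $\bil{\xi^2X_0}\ell=0$. It follows that
$\xi^2X_0$ is a linear combination of $X_0$ and the $\partial_iX_0$.
By \eqref{lip} and \eqref{contact} this implies
$H(\xi,\xi)=\bil{\xi^2X}Y=O(s^M)$.

Now let $\eta=s\partial_s$. The first $m+1$ entries of $\eta X$ are
$(0,Ms^Me)$. As $\eta Y=O(s)$ and $\xi Y=\ell+O(s)$ lie in $L$, we find
$$H(\eta,\eta)=O(s^{M+1}),\qquad H(\eta,\xi)=-M\ell(e)s^M+O(s^{M+1}).$$
This contradicts $H(\eta,\xi)^2\le H(\eta,\eta)H(\xi,\xi)$ for small
$s>0$.
\end{proof}

\begin{lab}\label{stage0}
Choose a real linear map $\pi_0\colon V^*\to\R^{I_0}$ that is injective
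on the span of the $\partial_iY_0$. The equation
$\pi_0Y_0(\tilde z^0)=\pi_0Y(z,s)$ has a Nash solution
$\tilde z^0=z^0+O(s)$. Use it as the new $z^0$. Then $Y-Y_0$ takes
values in $\ker(\pi_0)$. If $Y=Y_0$, give weight $\infty$ to all other
variables. Then (N1) follows from \eqref{contact}, and we are done.

Otherwise $Y=Y_0+s^bw(z)+O(s^{b+1})$ with $b\ge1$ and $w\ne0$. After
multiplying $s$ by a positive function of $z$, one entry of $w$ is the
constant $\pm1$. By the constant rank theorem we can change the
variables outside $z^0$ so that $w$ depends only on $z^0$ and further
variables $z^1=(z_j)_{j\in I_1}$, with the $\partial_jw$ ($j\in I_1$)
linearly independent. The variables $z^1$ get weight $b$. Since
$\pi_0w=0$ and $w$ has a constant nonzero entry, the vectors
$\partial_iY_0$ ($i\in I_0$), $w$, $\partial_jw$ ($j\in I_1$) are
linearly independent.

Put $v=-H_0^{-1}\bigl(\bil{X_0}{\partial_iw}\bigr)_{i\in I_0}$. We
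distinguish two cases.
\begin{itemize}
\item[(A)]
$v$ depends only on $z^0$ and $z^1$. Put
$\tilde w=w+\sum_{i\in I_0}v_i\,\partial_iY_0$. Then
$\bil{X_0}{\partial_i\tilde w}=0$ for $i\in I_0$.
\item[(B)]
$\partial_lv\ne0$ for some $l\notin I_0\cup I_1$. Put $\tilde w=w$.
\end{itemize}
In both cases $\tilde w$ depends only on $z^0,\,z^1$, and the vectors
\begin{equation}\label{frame}
\partial_iY_0\ \ (i\in I_0),\qquad\tilde w,\qquad
\partial_j\tilde w\ \ (j\in I_1)
\end{equation}
are linearly independent. Choose a real linear map $\pi$ on $V^*$ that
sends them to a basis of its target. Consider the equation
$$s^{-b}\,\pi\Bigl(Y_0(z^0+s^b\alpha)+(\gamma s)^b\,
\tilde w(z^0+s^b\alpha,\,z^1+\beta)-Y(z,s)\Bigr)\>=\>0$$
for unknowns $\alpha,\,\beta,\,\gamma$. Its left hand side is Nash. At
$s=0$ it is solved by $\beta=0$, $\gamma=1$, and $\alpha=-v$ in case (A),
$\alpha=0$ in case (B). This is true even without applying $\pi$, and the
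Jacobian at this solution is invertible by the choice of $\pi$. Solve the
equation by the implicit function theorem, and use $z^0+s^b\alpha$,
$z^1+\beta$, $\gamma s$ as the new $z^0,\,z^1,\,s$. Then
\begin{equation}\label{rho}
Y\>=\>Y_0+s^bY_b+\rho,\qquad Y_b=\tilde w,\qquad\rho=O(s^{b+1}),\qquad
\pi\rho=0.
\end{equation}
We have $g=0$ in case (A), and $g=-H_0v\ne0$ in case (B).
\end{lab}

\begin{lab}\label{stage2}
Next we assign the other weights, without changing $z^0,\,z^1,\,s$.
Suppose that the variables $z_i$ ($i\in I$) have received finite weights,
and put $E_i=\partial_iY_{c_i}$. Suppose also that there is a real
linear map $\pi_I$ on $V^*$ such that $\pi_IY$ depends only on $s$ and
the $z_i$ ($i\in I$), and such that the images of $Y_b$ and the $E_i$
($i\in I$) are linearly independent. This holds for $I=I_0\cup I_1$ with
$\pi_I=\pi$.

If $\partial_lY=0$ for all $l\notin I$, these variables get weight
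$\infty$ and we stop. Otherwise let $r$ be minimal such that the
$\partial_lY_r$ ($l\notin I$) span a nonzero space, say of dimension
$k$. This space lies in $\ker(\pi_I)$. Choose a real linear map
$\pi'\colon V^*\to\R^k$ that is injective on it. The $k$ entries of
$$s^{-r}\,\pi'\Bigl(Y-\sum_{j<r}s^jY_j\Bigr)$$
can replace $k$ suitable variables $z_l$ with $l\notin I$. Give them
weight $r$. This change does not affect the $Y_j$ with $j<r$, and
afterwards $Y_r$ depends only on variables that have a weight. The
hypotheses now hold for the enlarged set $I$, with the map
$(\pi_I,\pi')$.

After finitely many steps all weights are assigned. The first part of
(N1) holds by construction, and the vectors $Y_b$ and $E_i$
($c_i<\infty$) are linearly independent. The lowest terms in
$\bil X{\partial_iY}=0$ and $\bil X{\partial_sY}=0$ give
\begin{equation}\label{annih}
\bil{X_0}{E_i}\>=\>\bil{X_0}{Y_b}\>=\>0,
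\end{equation}
which includes the second part of (N1).
\end{lab}

\begin{lem}\label{span}
For $0\le c<\infty$ let $\Lambda_c$ be the space of forms in $L$ that
annihilate $X_0$ and all $\partial_lX_0$ with $c_l>c$. Then $Y_b$ and
the $E_i$ with $c_i\le c$ are a basis of $\Lambda_c$.
\end{lem}

\begin{proof}
A form $\ell(z)\in L$ with $\bil{X_0}\ell=0$ lies in $\Lambda_c$ if and
only if $\bil{X_0}{\partial_l\ell}=0$ whenever $c_l>c$. So the listed
vectors lie in $\Lambda_c$, by (N1) and \eqref{annih}. They are linearly
independent, and
$\dim(\Lambda_c)=m-\#\{l\colon c_l>c\}=1+\#\{i\colon c_i\le c\}$.
\end{proof}

\begin{lab}
\emph{Proof of} (N2). Let $c>0$. For $c_i=c_j=c$ we have
$H(\partial_i,\partial_j)=s^c(H_c)_{ij}+O(s^{c+1})$, so $H_c$ is positive
semidefinite. By \eqref{annih},
$(H_c)_{ij}=-\bil{\partial_iX_0}{E_j}$. If $(t_j)$ is in the kernel of
$H_c$, the form $\sum_jt_jE_j\in\Lambda_c$ therefore lies in
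$\Lambda_{c-1}$. By Lemma \ref{span} all $t_j$ are zero.
\end{lab}

\begin{lab}
\emph{Proof of} (N3), \emph{and of} (N4) \emph{in case} (A). Let $a>b$
be the order of $\rho$ in $s$. For the moment we allow $a=\infty$, in
which case $O(s^{a-b})$ means zero. From \eqref{contact} and \eqref{rho}
we get
\begin{equation}\label{pairings}
\begin{gathered}
\bil X{Y_b}=O(s^{a-b}),\qquad
\bil X{\partial_jY_b}=O(s^{a-b})\quad(j\in I_1),\\
\bil X{\partial_iY_0}+s^b\bil X{\partial_iY_b}=O(s^a)\quad(i\in I_0).
\end{gathered}
\end{equation}
In case (A) we have $g=0$, so $\partial_iY_b\in\Lambda_b$ for
$i\in I_0$. By Lemma \ref{span} it is a linear combination of the
vectors \eqref{frame}. Pairing with $X$, we see from \eqref{pairings}
that the vector $h=(\bil X{\partial_iY_b})_{i\in I_0}$ satisfies
$h=s^bAh+O(s^{a-b})$ for some matrix $A$ over $\calO$. Hence
$h=O(s^{a-b})$, which is (N4)(i). If $a$ were infinite, $X$ would be
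annihilated by all vectors \eqref{frame}. These are $k+1$ independent
affine functions depending on $k=|I_0|+|I_1|$ parameters. Their common
zeros sweep out a set of dimension at most $m-1$, whereas the positive
side is open. So $a<\infty$.

In case (B), use $\lambda=s^b$ as a coordinate for $s>0$. Then
$H(\partial_\lambda,\partial_i)=g_i+O(s)$ for $i\in I_0$, while
$H(\partial_i,\partial_i)$ is bounded. Since $g\ne0$, the function
$H(\partial_\lambda,\partial_\lambda)=\bil X{\partial_\lambda^2\rho}$
cannot tend to zero with $s$. So $a\le2b$.

In both cases $a$ is finite, and no weight lies strictly between $b$ and
$a$. If $\kappa$ were zero, (N1) would give $Y_a\in\Lambda_b$. This is
impossible, because $\pi Y_a=0$ and $\pi$ is injective on $\Lambda_b$.
The lowest term of $H(\partial_\lambda,\partial_\lambda)\ge0$ is thus
$\frac ab(\frac ab-1)\kappa s^{a-2b}$, and so $\kappa>0$. The formula
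for $\bil X{Y_b}$ follows from $\bil X{\partial_sY}=0$, and the rest of
(N3) is contained in \eqref{pairings}.
\end{lab}

\begin{lab}
\emph{Proof of} (N4) \emph{in case} (B). We may assume $a=2b$. Fix
$q\in W$, and let $F$ be a small neighborhood of $q$ in the fibre of
$(z^0,z^1)$. The affine functions \eqref{frame} are the same for all
points of $F$, and they vanish on $F$ by \eqref{annih}. They cut out an
affine space of dimension $m-1-|I_0|-|I_1|=\dim(F)$. So $F$ is open in
this affine space.

For $x\in F$ consider $\bil{X(x)}Y\ge0$ as a function of $\delta$ and
$\lambda=s^b\ge0$, where $Y$ is evaluated at $z^0=z^0(q)+\delta$ and at
the remaining $z$-coordinates of $q$. Its constant and linear terms
vanish. So it equals
$\frac12(\delta,\lambda)\,G_x\,(\delta,\lambda)^t+o(|\delta|^2+\lambda^2)$
with
$$G_x\>=\>\begin{pmatrix}H_0(x)&g(x)\\g(x)^t&2\bil{X(x)}{Y_a(q)}
\end{pmatrix}.$$
Therefore $G_x$ is positive semidefinite. It is an affine function of
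$x\in F$, and $G_q=G(q)$. Suppose that $G$ is singular. Then $(v(q),1)$
spans the kernel of $G(q)$. The value of the quadratic form $G_x$ at
this vector is a non-negative affine function on $F$ that vanishes at
the interior point $q$. So it vanishes identically, which gives
$H_0(x)v(q)+g(x)=0$, that is, $v(x)=v(q)$. Thus $v$ is locally constant
on the fibres of $(z^0,z^1)$, contrary to (B). Hence (iii) holds.
\end{lab}

\begin{lab}\label{zeta}
\emph{Proof of} (N5). We have $\bil{X_0}\nu=0$. Moreover
$\bil{X_0}{\partial_l\nu}=0$ for all $l$, by the definition of $\nu$ if
$l\in I_0$ and by (N1) otherwise. So $\nu$ vanishes on the tangent
hyperplane of $W$. As $\nu\ne0$ it follows that $\nu(e)\ne0$.

Fix $p\in W$. By Lemma \ref{levelzero} and the implicit function theorem,
for every $x\in U$ near $p$ the function
$z^0\mapsto\bil{X(x)}{Y_0(z^0)}$ has a unique critical point $\zeta(x)$
near $z^0(p)$. It is a Nash function of the vector $X(x)$. The critical
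value
$$\varphi(x)\>=\>\bil{X(x)}{Y_0(\zeta(x))}$$
is continuous and vanishes on $W$. It is non-negative, since $Y_0$ is a
limit of tangents. On the positive side, \eqref{pairings} gives
$\zeta=z^0+s^bH_0^{-1}g+O(s^{b+1})$, and hence
$Y-Y_0(\zeta)=s^b\nu+O(s^{b+1})$. Along the ray $p+ue(p)$, $u>0$, we
therefore have
$$\frac{d\varphi}{du}\>=\>\Bigl\langle\frac{dX}{du},\,Y_0(\zeta)-Y
\Bigr\rangle\>=\>-s^b\bigl(\nu(e)(p)+o(1)\bigr).$$
Since $\varphi\ge0$ and $\varphi(p)=0$, this forces $\nu(e)<0$.
Proposition \ref{normalform} is proved.
\qed
\end{lab}


\section{Proof of the main theorem}\label{proof}

\begin{lab}\label{G1}
We begin with (G1). Let $p$ lie in an open cell on which the Hessian has
rank $k$. The map $Y$ has rank $k$ as well. So there are Nash
coordinates $z_1,\dots,z_m$ centered at $p$ such that $Y$ depends only on
$z_1,\dots,z_k$, and $H$ is positive definite in these variables. Apply
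Section \ref{kernels}, with $s$ as a dummy variable, to
$\theta=\frac12\sum_{i,j\le k}H(\partial_i,\partial_j)(p)\,
\Delta z_i\Delta z_j$. It dominates $(\Delta z_i)^2$ for $i\le k$. By
Lemma \ref{taylor} we have $D=\bil X{TY}\equiv\theta$. So $D\in\calC$,
and $p$ is good.
\end{lab}

\begin{lab}\label{setup}
For (G2), choose $W\in\calU$ so that Proposition \ref{normalform} holds
for each of the two sides, and fix $p\in W$. The union of the two sides
is dense near $p$. Functions on one side may be extended by zero to the
other. So it suffices to write $D(x,y)$ as a sum of binomial squares on
each of the four products of two sides. By symmetry we may assume that
$y$ is on the positive side.

Use the coordinates of Proposition \ref{normalform}, centered at $p$. For
finite $c$ let $Q_c$ be the quadratic form with matrix $\frac12H_c(p)$
in the $\Delta z_i$ with $c_i=c$. It is zero if there is no such
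variable. Suppose that $\theta\in\calC$ satisfies
$\theta-\sum_{c\le r}s'^{\,c}Q_c\in\calC$ for some $r$. By (N2),
$s'^{\,r}(\Delta z_i)^2$ is then dominated for $c_i\le r$ and negligible
for $c_i<r$. By \ref{rules}(c), $s'^{\,r}\Delta z_i\Delta z_j$ is
negligible for $c_i<r$ and $c_j\le r$. So Lemma \ref{taylor} and (N1)
give
\begin{equation}\label{level}
s'^{\,r}\bil{\tilde X}{TY_r}\>\equiv\>s'^{\,r}Q_r
\end{equation}
for every vector $\tilde X$ of germs with $\tilde X(0)=X(p)$.
\end{lab}

\begin{lab}\label{same}
\emph{Both points on the positive side.} If $Y=Y_0$, take $\theta=Q_0$.
Then $D\equiv\theta$ by \eqref{level}. Otherwise put
$$\Gamma\>=\>T(s^a)-\frac ab\,s^{a-b}\,T(s^b),\qquad
\theta\>=\>\kappa(p)\,\Gamma+\sum_cs'^{\,c}Q_c.$$
From $T(s^r)=(\Delta s)^2\sum_{j=0}^{r-2}(r-1-j)s^{r-2-j}s'^{\,j}$ we
get
$$\Gamma\>=\>(\Delta s)^2\sum_{j=0}^{a-2}\gamma_j\,s^{a-2-j}s'^{\,j},
\qquad\gamma_j=\begin{cases}(j+1)(\frac ab-1)&\text{if }j<b,\\
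a-1-j&\text{if }j\ge b.\end{cases}$$
All $\gamma_j$ are positive. So $\theta\in\calC$, and
$I^{a-2}(\Delta s)^2\subset\calD$ for the ideal $I$ generated by $s$ and
$s'$. In particular, Lemma \ref{cross} applies for all $r\ge a$.

Let $N\ge a$ be an upper bound for the finite weights, and write
$Y=\sum_{r\le N}s^rY_r+s^{N+1}R$. The germ $R$ depends only on $s$ and
the variables of finite weight. By \eqref{contact} and \eqref{product},
\begin{equation}\label{expand}
\begin{split}
D\>=\>{}&\sum_{r\le N}\Bigl(\bil X{Y_r}\,T(s^r)+\Delta(s^r)\bil X{dY_r}
+s'^{\,r}\bil X{TY_r}\Bigr)\\&+\bil X{T(s^{N+1}R)}.
\end{split}
\end{equation}
We go through these terms.
\begin{itemize}
\item
The third terms add up to $\sum_cs'^{\,c}Q_c$ modulo $\calD_0$, by
\eqref{level}.
\item
The first terms with $r=b$ and $r=a$ add up to $\kappa(p)\Gamma$ modulo
$\m I^{a-2}(\Delta s)^2$, by (N3). Those with $r>a$ lie in
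$I^{a-1}(\Delta s)^2\subset\calD_0$. The others are zero.
\item
For $r\ge a$, the second term is the sum of the elements
$\bil X{\partial_iY_r}\,\Delta(s^r)\Delta z_i$ with $c_i\le r$. By Lemma
\ref{cross}, $\Delta(s^r)\Delta z_i$ is dominated, and is negligible if
$c_i<r$. If $c_i=r$, its coefficient lies in $\m$ by (N1). So the term
is negligible.
\item
For $r=b$, those summands of the second term for which
$\bil X{\partial_iY_b}=O(s^{a-b})$ lie in $I^{a-1}\Delta s\,\Delta z_i$.
They are negligible by Lemma \ref{cross}, since $c_i\le b<a$. This
covers all $i$ with $c_i=b$, and in case (N4)(i) also all $i$ with
$c_i=0$.
\item
The last term is negligible. Indeed, expand it by \eqref{product}. The
elements $T(s^{N+1})$ and $\Delta(s^{N+1})\Delta s$ lie in
$I^{a-1}(\Delta s)^2$. For $c_i\le N$ the element
$\Delta(s^{N+1})\Delta z_i$ is negligible by Lemma \ref{cross}. Finally
$s'^{\,N}TR$ has entries in $\calD$, by Lemma \ref{taylor} applied to
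$s$ and the variables of finite weight.
\end{itemize}
In case (i) of (N4) we have shown $D\equiv\theta$. In the other two
cases
$$D\>\equiv\>\theta+\sum_{c_i=0}\bil X{\partial_iY_b}\,\Delta(s^b)\,
\Delta z_i.$$
Here $(\Delta(s^b))^2\in I^{2b-2}(\Delta s)^2$ is negligible in case
(ii) and dominated in case (iii). Since
$(\Delta(s^b)+t\Delta z_i)^2\in\calC$ for all $t\in\R$, the same is true
for $\Delta(s^b)\Delta z_i$ by \ref{rules}(c). So $D\equiv\theta$ in
case (ii). In case (iii) we have $\Gamma=(\Delta(s^b))^2$, and
$$D\>\equiv\>\tfrac12\bigl(\Delta z^0,\Delta(s^b)\bigr)\,G(p)\,
\bigl(\Delta z^0,\Delta(s^b)\bigr)^t+\sum_{c>0}s'^{\,c}Q_c.$$
As $G(p)$ is positive definite, the right hand side lies in
$\varepsilon\theta+\calC$ for some $\varepsilon>0$. Thus $D\in\calC$ in
all cases.
\end{lab}

\begin{lab}
\emph{Points on opposite sides.} The variables $z$ of Proposition
\ref{normalform} restrict to coordinates on $W$. Parametrize the negative
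side by $x=x_0(z)-s^Me(z)$, with $M$ as in \ref{generic} for that side,
and let $\tilde X$ be $X(x)$ in these coordinates. By \eqref{lip}, the
critical point from \ref{zeta} satisfies $\zeta(x)=z^0+O(s^M)$. Use
$\zeta$ in place of $z^0$ on the negative side. Then
\begin{equation}\label{minus}
\tilde X=X_0+s^ME,\qquad\bil{\tilde X}{dY_0}=0,\qquad
\bil{\tilde X}{Y_0}=\varphi\ge0,
\end{equation}
where $E(0)$ is of the form $(0,-e(p),*)$ modulo the
$\partial_iX_0(p)$. The kernel to be considered is
$D=\bil{\tilde X}{Y'}\in\calA$. Note that $\varphi\in\calC$, being a
non-negative function of the first point alone. If $Y=Y_0$, take
$\theta=Q_0$. Then $D=\varphi+\bil{\tilde X}{TY_0}\equiv\varphi+\theta$,
and we are done.

Otherwise take $\theta=Q_0+s'^{\,b}Q_b+\kappa(p)s'^{\,a}$. Substitute
$Y_r'=Y_r+dY_r+TY_r$ for $r=0$ and $r=b$. Using (N1), \eqref{annih},
\eqref{level} and \eqref{minus} we find
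$$D\>\equiv\>\varphi+s^Ms'^{\,b}\bil E{Y_b+dY_b}+\theta+
\sum_{c_i=0}g_i\,s'^{\,b}\Delta z_i.$$
By \eqref{minus} we have $\bil E{\partial_iY_0}=0$. So the value of
$\bil E{Y_b+dY_b}$ at the origin is $\bil{E(0)}{\nu(p)}=-\nu(e)(p)$,
which is positive by (N5). The second summand therefore lies in $\calC$.

It remains to treat the final sum. In case (i) of (N4) it is zero. In
the other cases we use that $(s'^{\,b}+t\Delta z_i)^2$ is a binomial
square for all $t\in\R$. In case (ii) the element $s'^{\,2b}$ is
negligible, and hence so is the sum. In case (iii) the products
$s'^{\,b}\Delta z_i$ are dominated, and $\theta$ plus the sum is
congruent to
$$\tfrac12(\Delta z^0,s'^{\,b})\,G(p)\,(\Delta z^0,s'^{\,b})^t+
s'^{\,b}Q_b.$$
The square of any real linear form in $\Delta z^0$ and $s'^{\,b}$ is a
binomial square. So this expression lies in $\varepsilon\theta+\calC$
for some $\varepsilon>0$. Again $D\in\calC$ in all cases.

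Hence $p$ is good. This proves (G2), and with it Theorems
\ref{mainthm2} and \ref{mainthm}.
\qed
\end{lab}


\section{Optimality of the bound}\label{optimal}

To prove Theorem \ref{sharp} it suffices to treat $n=4$ in (a) and $n=5$
in (b), with $Z$ a curve. The general case follows by multiplying $K$
and $Z$ with a cube, since local representability passes to affine
sections.

\begin{lab}
\emph{Proof of} (a). Let $Z=\{(t,t^2,t^3,t^4)\colon|t|\le1\}$ and
$K=\conv(Z)$. We use Averkov's theorem \cite{av}, which extends an
argument of Fawzi \cite{fa}, in the form given in
\cite[Sect.~2]{sch:sxdeg}. It says that a closed convex \sa\ set $C$ is
not socr if it has arbitrarily large finite subsets $S$ with the
following property: for any two points of $S$, some affine function that
is non-negative on $C$ vanishes at these two points and at no other
point of $S$. If a polytope $P$ is a neighborhood of a point of $Z$, then
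$K\cap P$ contains an arc of $Z$. The polynomials $(t-t_1)^2(t-t_2)^2$
show that every finite subset of this arc has the property.
\end{lab}

\begin{lab}
\emph{Proof of} (b). Let $K\subset\R^5$ be the convex hull of the points
$$\phi(t,\sigma)\>=\>(t,\ t^2,\ t^3,\ \sigma^3,\ t^4+t\sigma^3+\sigma^4),
\qquad|t|\le1,\quad0\le\sigma\le1,$$
and let $Z=\{\phi(t,0)\colon|t|<1\}$. For $\tau>0$ put
$$F_\tau(h,\sigma)\>=\>(h^2-\tau^2)^2+\sigma^3(h+2\tau)+\sigma^4.$$
This is non-negative for $\sigma\ge0$. That is clear if $h\ge-2\tau$.
Otherwise $(h^2-\tau^2)^2\ge\frac9{16}h^4$, while
$\sigma^3|h|\le\frac14h^4+\frac34\sigma^4$. For every $t_1\in\R$ the
polynomial $F_\tau(t-t_1,\sigma)$ is an affine function of
$\phi(t,\sigma)$. So it defines an affine function that is non-negative
on $K$.

Suppose that $K\cap P$ is a spectrahedral shadow, where the polytope $P$
is a neighborhood of $\phi(t_0,0)\in Z$. Then all affine functions that
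are non-negative on $K\cap P$ are sums of squares from one
finite-dimensional space of \sa\ functions \cite[Sect.~2]{sch:sxdeg}.
We pull this space back by $\phi$ and pass to initial forms at a general
point, following the method of \cite{sch:hn}. For general $t_1$ near
$t_0$, its elements are convergent power series in $h=t-t_1$ and
$\sigma^{1/M}$, divided by a power of $\sigma$, on a region where $|h|$
and $\sigma>0$ are small. Choose a basis $g_1,\dots,g_k$ of the space of
these germs whose lowest homogeneous parts $g_j^0$, of degrees $d_j$, are
linearly independent. Then
$g_j^\tau(h,\sigma)=\tau^{-d_j}g_j(\tau h,\tau\sigma)$ tends to $g_j^0$
as $\tau\to0$, at every point with $\sigma>0$. We have
$$F_1(h,\sigma)\>=\>\tau^{-4}F_\tau(\tau h,\tau\sigma)\>=\>
\sum_{i,j}A_{ij}(\tau)\,g_i^\tau g_j^\tau$$
with positive semidefinite matrices $A(\tau)$. Evaluate at $k$ points
at which the vectors $(g_1^0,\dots,g_k^0)$ are linearly independent.
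This shows that $A(\tau)$ stays bounded as $\tau\to0$. Passing to a
limit, we see that $F_1$ is a sum of squares in
$\R[h,\sigma^{\pm1/M}]$.

Let $q^2$ be one of these squares. Since $q^2\le F_1$, we can write
$q=q_2(\sigma)h^2+q_1(\sigma)h+q_0(\sigma)$, and
$$2|h\,q_1(\sigma)|\>=\>|q(h,\sigma)-q(-h,\sigma)|\>\le\>
F_1(h,\sigma)^{1/2}+F_1(-h,\sigma)^{1/2}.$$
Taking $h=1$ and $\sigma\to0$ shows that every exponent in $q_1$ is at
least $\frac32$. Taking $h=\sigma\to\infty$ shows that every exponent is
at most $1$. So $q_1=0$ for each square, and $F_1$ is even in $h$. But
$F_1$ contains the term $\sigma^3h$. This contradiction completes the
proof of Theorem \ref{sharp}.
\qed
\end{lab}


\end{document}
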